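# Borel summability of $\mathfrak b$-Hurwitz theory and refined topological recursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the genus expansion of weighted double $\mathfrak b$-Hurwitz numbers is Borel summable, and that its Borel sum is exactly the logarithm of the tau function. This holds for all real $\mathfrak b$, all small times, and every rational weight that is bounded at infinity and has real poles. In particular, refined topological recursion is Borel summable on the corresponding degree-two spectral curves, with internal faces. The main step is a zero-free region for the tau function that is uniform in $\hbar$. As an application, we establish the topological expansion of the Harish-Chandra–Itzykson–Zuber integral with small complex arguments for every $\beta>0$, including the orthogonal and symplectic cases.

## 1. Introduction

Topological recursion [EO07] produces the terms of a genus expansion one at a time. Chidambaram, Dołęga and Osuga [CDO24] showed that its refinement [KO23] produces the genus expansion of several tau functions built from Jack polynomials, among them those of the classical $\beta$-ensembles. These expansions diverge in general, so it is a separate question whether they determine the functions they came from.

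Such expansions are expected to be Borel summable; see [IM24], and [AMP24] for the refined setting. Borot, Eynard and Giacchetto [BEG24] proved factorial bounds for the unrefined recursion, so that the Borel transform converges near the origin. Summability requires its continuation along a whole ray. To our knowledge, this has been accessible only for special curves, where a closed formula [IK23, FO26] or a Painlevé equation [KK13] is available.

### The tau function

Fix $\alpha>0$ and put $\mathfrak b=\alpha^{-1/2}-\alpha^{1/2}$. Let $e_\lambda$ be the Jack polynomial of norm one, and $\tilde c(\square)$ the deformed content of a box (see Section 2.1). For a rational function $G$ with $G(0)=1$ and times $p=(p_k)_{k\ge1}$, $q=(q_k)_{k\geq1}$, set
$$
\tau_G=\sum_\lambda e_\lambda(p/\hbar)\,e_\lambda(q/\hbar)\prod_{\square\in\lambda}G(\hbar\tilde c(\square)). \tag{1.1}
$$
Chapuy and Dołęga [CD22] proved that, as a formal series,
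$$
\hbar^2\log\tau_G=\sum_{g\in\frac12\mathbb Z_{\ge0}}\hbar^{2g}F_g(p,q), \tag{1.2}
$$
where $F_g$ counts weighted branched coverings by connected, possibly non-orientable, surfaces of Euler characteristic $2-2g$. All the models of [CDO24] are specializations of (1.1).

We grade series by $|\lambda|$ and write $[\,\cdot\,]_d$ for the part of degree $d$. Convergence of $F_g$ means convergence of $\sum_d[F_g]_d$. We put
$$
\mathbb D_\rho=\{(p,q):\ |p_k|,|q_k|\le\rho^k\text{ for all }k\},\qquad \gamma=\max(\alpha^{1/2},\alpha^{-1/2}).
$$

### Borel summability

Our main result turns (1.2) into an equality of functions.

**Theorem 1.1.** *Let $G$ be a non-constant rational function with $G(0)=1$ that is bounded at infinity and has only real poles. Let $\Lambda$ be $\gamma$ divided by the smallest modulus of a pole. There is $\varepsilon>0$ such that the following holds for $0<\rho<\varepsilon$ and $(p,q)\in\mathbb D_\rho$.*

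*(i) Every $F_g$ converges, and the Borel transform $\widehat F(\xi)=\sum_gF_g\,\xi^{2g}/(2g)!$ extends holomorphically to the strip*
$$
|\operatorname{Re}\xi|<\frac2\Lambda\log\frac\varepsilon\rho .
$$
*On each closed substrip, $\widehat F(\xi)=O(e^{|\xi|})$ uniformly in $(p,q)$.*

*(ii) If $\pm\operatorname{Im}(1/\hbar)>1$, then (1.1) converges to a non-zero number, and*
$$
\hbar^2\log\tau_G=\frac1\hbar\int_0^{\mp i\infty}e^{-\xi/\hbar}\,\widehat F(\xi)\,d\xi. \tag{1.3}
$$

No exponentially small corrections appear in (1.3). In general the width of the strip is optimal up to an additive constant (Remark 5.4). Poles lying on any other line through the origin are handled by rotating $\hbar$, $p$ and $q$.

**Corollary 1.2.** *Let $u_1,u_2\in\mathbb C^*$ and $v\in\mathbb R^*$, and consider one of the weights*
$$
\frac{(u_1+z)(u_2+z)}{v-z},\qquad \frac{u_1+z}{v-z},\qquad \frac1{v-z}.
$$
*Fix weights for the internal faces, and let $\omega_{g,n}$ be the refined topological recursion correlators on the spectral curve constructed in [CDO24]. If the degree parameter $t$ is small, then for every $n$ the series $\sum_g\hbar^{2g}\omega_{g,n}$ is Borel summable along both imaginary half-axes, on the sheet $|X_i|\ge1$ containing $z_i=0$. Up to the explicit shifts of $\omega_{0,1}$ and $\omega_{\frac12,1}$, its sum is the $n$-point function of $\hbar^2\log\tau$.*

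At $\mathfrak b=0$, the same argument applies to ordinary topological recursion on the spectral curves of arbitrary degree found in [BCCG24, BDKS25], for every weight allowed in Theorem 1.1.

### Application to spherical integrals

Let $\beta=2/\alpha$. For $\mathbf x,\mathbf y\in\mathbb C^n$, consider the multivariate Bessel function
$$
I_n(\mathbf x,\mathbf y)={}_0F_0^{(\alpha)}\big(\tfrac{\beta n}2\mathbf x,\mathbf y\big).
$$
For $\beta=1,2,4$ this is the Harish-Chandra–Itzykson–Zuber (HCIZ) integral $\int\exp\big(\frac{\beta n}2\sum_{i,j}x_iy_j|V_{ij}|^2\big)dV$ over $O(n)$, $U(n)$ or $Sp(n)$.

**Theorem 1.3.** *For every $\beta>0$ there are $\rho,C>0$ such that, for all $n\geq 1$, the function $I_n$ has no zero with $|x_i|,|y_i|\le\rho$. On this polydisc, for all $m\ge0$,*
$$
\Big|\hbar^2\log I_n-\sum_{2g<m}\hbar^{2g}F_g(p,q)\Big|\le 2\,m!\,(C/n)^m .
$$
*Here $\hbar=\sqrt\alpha/n$, $p_k=\frac1n\sum_ix_i^k$, $q_k=\frac1n\sum_iy_i^k$, and $F_g$ is the series of $\mathfrak b$-monotone double Hurwitz numbers, with $G=1/(1+z)$.*

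For small real arguments, the leading order was obtained for $\beta=1,2$ in [CGM09], and all orders for $\beta=2$ in [GN15]. Goulden, Guay-Paquet and Novak [GGN14] showed that convergence of the unitary free energy for complex arguments is equivalent to a zero-free region independent of $n$. Novak [Nov20] treats the complex unitary case. For general $\beta$ the formal expansion follows from [CD22]; see also [BCD23, Xu26]. For $\beta\ne2$ we know of no earlier proof even of the non-vanishing.

### Absence of zeros

Both theorems rest on a statement about a larger class of series, which includes truncations of (1.1).

**Definition 1.4.** Let $r\ge1$, $M\ge1$ and $\hbar\in\mathbb C^*$. A family of complex numbers $(W_\lambda)$ is *$(r,M)$-admissible* if $W_\emptyset=1$, $|W_\lambda|\le M^{|\lambda|}$, and there are polynomials
$$
P=\prod_{j=1}^r(1-\kappa_jz),\qquad Q=\prod_{j=1}^r(1-\nu_jz),\qquad|\kappa_j|,|\nu_j|\le M,
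$$
such that $Q(\hbar\tilde c(\square))\,W_{\lambda\cup\square}=P(\hbar\tilde c(\square))\,W_\lambda$ whenever the box $\square$ can be added to $\lambda$. We put $\tau_W=\sum_\lambda W_\lambda\,e_\lambda(p/\hbar)e_\lambda(q/\hbar)$.

**Theorem 1.5.** *There is $\varepsilon=\varepsilon(\alpha,r,M)>0$ such that, for every $\hbar\in\mathbb C^*$ and every $(r,M)$-admissible family, $\tau_W$ converges absolutely and has no zero on $\mathbb D_\varepsilon$. Moreover, for $\rho\le\varepsilon$ and $(p,q)\in\mathbb D_\rho$,*
$$
\big|\hbar^2[\log\tau_W]_d\big|\le(\rho/\varepsilon)^{2d}. \tag{1.4}
$$

The terms of $\tau_W$ can be as large as $e^{c/|\hbar|^2}$ and have varying phases. The triangle inequality therefore gives a zero-free region only of radius $O(|\hbar|)$.

### Context and open questions

The proof of Theorem 1.5 follows the coherent-state method of Hepp [Hep74]: we recentre the tau function along a classical trajectory and control the fluctuations by an energy estimate. The trajectory is complex, so the evolution is not unitary. We compensate by shrinking an analytic norm, as in the abstract Cauchy–Kovalevskaya theorem.

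The evolution comes from the equations of [CD22], written with the Lax operator of Nazarov and Sklyanin [NS13]. These equations have too high an order for such an estimate. The key observation is that $P$ and $Q$ can be divided by a common polynomial. The constraints are then built from a resolvent of a self-adjoint operator, and their nonlinear part is dominated by the degree operator. Resolvents of the classical Lax operator play a similar regularizing role in [KLV24]. Neither KP integrability nor a positive measure is used.

Our results are limited to small times and, for summability, to the two imaginary directions. We do not continue $\widehat F$ beyond the strip. For polynomial weights, such as those of maps and bipartite maps, (1.1) diverges in general, and we obtain only the factorial bound of Proposition 5.2.

## 2. Jack polynomials and constraints

### 2.1. Jack polynomials

Let $\mathcal F=\mathbb C[\tilde p_1,\tilde p_2,\dots]$, where $\tilde p_k$ is $\alpha^{-1/2}$ times the $k$-th power sum. For $k\ge1$ put
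$$
a_{-k}=\tilde p_k,\qquad a_k=k\,\partial_{\tilde p_k},\qquad \mathsf J_{\pm k}=\hbar a_{\pm k},\qquad E=\sum_{k\ge1}a_{-k}a_k .
$$
Thus $E$ is the degree operator. We give $\mathcal F$ the Hermitian product with $\|1\|=1$ and $a_k^*=a_{-k}$. A superscript $\mathsf t$ denotes transposition for the corresponding bilinear form, so that $\mathsf J_n^{\mathsf t}=\mathsf J_{-n}$.

Let $J_\lambda$ be the integral Jack polynomial and $e_\lambda=J_\lambda/\|J_\lambda\|$. The box in column $x$ and row $y$ has content $\tilde c=\alpha^{1/2}(x-1)-\alpha^{-1/2}(y-1)$. We use the following facts from [Sta89].

- The $e_\lambda$ have real coefficients and form an orthonormal basis. Hence
$$
\sum_\lambda e_\lambda(\tilde p)e_\lambda(\tilde q)=\exp\sum_{k\geq1}\frac{\tilde p_k\tilde q_k}k. \tag{2.1}
$$
- The product $\tilde p_ke_\mu$ involves only those $e_\lambda$ with $\lambda\supset\mu$.
- There are specializations
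$$
J_\lambda\big|_{\tilde p_k=ux^k/\hbar}=\Big(\frac{x\sqrt\alpha}\hbar\Big)^{|\lambda|}\prod_{\square\in\lambda}(u+\hbar\tilde c(\square)),\qquad J_\lambda\big|_{\tilde p_k=\delta_{k,1}x/\hbar}=\Big(\frac{x\sqrt\alpha}\hbar\Big)^{|\lambda|}. \tag{2.2}
$$

### 2.2. The Lax operator

Let $\mathcal K=\mathbb C[w]\otimes\mathcal F$, where the monomials $w^j$ are orthonormal and have degree $j$. For a Laurent series $U(w)$, let $T(U)$ be the Toeplitz operator: multiply by $U$ and discard negative powers. The Lax operator is
$$
\mathsf L=\sum_{n\ne0}T(w^n)\otimes\mathsf J_n-\hbar\mathfrak b\,w\partial_w .
$$
It preserves the total degree, and $\mathsf L/\hbar$ is real symmetric in each degree. So $f(\mathsf L)$ is defined for every function $f$ on the line $\hbar\mathbb R$.

Write $\iota_\eta\phi=\eta\otimes\phi$ and $\iota=\iota_1$. For $k\ge1$, define operators on $\mathcal F$ by
$$
\mathsf J^f_{-k}=\iota^{\mathsf t}\,\mathsf L\,\big(wf(\mathsf L)\big)^k\iota,\qquad \mathsf J^f_k=(\mathsf J^f_{-k})^{\mathsf t}. \tag{2.3}
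$$
Put $f_{\lambda/\mu}=\prod_{\square\in\lambda/\mu}f(\hbar\tilde c(\square))$ and $f_\lambda=f_{\lambda/\emptyset}$, and let $\hat fe_\lambda=f_\lambda e_\lambda$.

**Theorem 2.1** ([CD22, Section 5]). *For every polynomial $f$ and every $k\ge1$, one has $\hat f\,\mathsf J_{-k}=\mathsf J^f_{-k}\,\hat f$.*

This is the equation for $\partial\tau/\partial q_k$ in [CD22]. The operators $\Lambda_Y$, $Y_+$ and $\Theta_Y$ of that paper are $\sqrt\alpha\,\mathsf L/\hbar$, $w$ and $\sqrt\alpha\,\iota^{\mathsf t}\mathsf L/\hbar$.

### 2.3. Constraints for admissible families

Fix an admissible family, and let $\Omega=\sum_\lambda W_\lambda\,e_\lambda\otimes e_\lambda$. The point $\zeta=i\hbar/|\hbar|$ has distance $1$ from $\hbar\mathbb R$. Set
$$
\tilde P=\frac P{(1-z/\zeta)^r},\qquad\tilde Q=\frac Q{(1-z/\zeta)^r}.
$$
Each of these is a product of $r$ factors of the form
$$
A+B(\zeta-z)^{-1},\qquad |A|\le M,\quad|B|\le M+1. \tag{2.4}
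$$

**Proposition 2.2.** *For every $k\ge1$,*
$$
\big(\mathsf J^{\tilde P}_{-k}\otimes1-1\otimes\mathsf J^{\tilde Q}_k\big)\Omega=0,\qquad\big(\mathsf J^{\tilde Q}_k\otimes1-1\otimes\mathsf J^{\tilde P}_{-k}\big)\Omega=0. \tag{2.5}
$$

*Proof.* Write $\mathsf J_{-k}e_\mu=\sum_{\lambda\supset\mu}m_{\lambda\mu}e_\lambda$. If $f$ is a polynomial with $f_\mu\ne0$, Theorem 2.1 gives
$$
\mathsf J^f_{-k}e_\mu=\sum_{\lambda\supset\mu}f_{\lambda/\mu}\,m_{\lambda\mu}\,e_\lambda .
$$
Both sides are polynomials in finitely many values of $f$. By interpolation and continuity, the formula holds for every function $f$ on $\hbar\mathbb R$.

Adding the boxes of $\lambda/\mu$ one at a time gives $\tilde P_{\lambda/\mu}W_\mu=\tilde Q_{\lambda/\mu}W_\lambda$. After multiplication by $m_{\lambda\mu}$, this is the coefficient of $e_\lambda\otimes e_\mu$ in the first equation. The second follows by exchanging the two factors. ∎

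## 3. Expansion around a classical field

We now shift the modes $\mathsf J_n$ by constants and expand the operators (2.3) to first order. Fix $S\geq1$. In this section, $C$ denotes constants that depend only on $\alpha,r,M,S$.

### 3.1. A scale of Fock spaces

On a graded space with a Hermitian product, put $\|\phi\|_\sigma=\|e^{\sigma\deg}\phi\|$, and call the completion for this norm *level $\sigma$*. An operator is *tame* if it is bounded from level $\sigma$ to level $\sigma'$ whenever $-S\le\sigma'<\sigma\le S$. These bounds may depend on $\hbar$. Compositions and tensor products of tame operators are tame.

For a Laurent series $U=\sum_nU_nw^n$ and $R\ge1$, put $|U|_R=\sum_n|U_n|R^{|n|}$. This is a Banach algebra norm. Let $R_0=e^{S+1}$. At every level $|\sigma|\le S+1$, the operator $T(U)$ and its transpose have norm at most $|U|_{R_0}$.

**Lemma 3.1.** *The operator $\mathsf L$ is tame. If $\eta$ is a power series in $w$ with $\|\eta\|_{S+1}<\infty$, then at every level $|\sigma|\le S$ the operators*
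$$
\mathsf L\,\iota_\eta(E+1)^{-1/2}\qquad\text{and}\qquad(E+1)^{-1/2}\iota_\eta^{\mathsf t}\,\mathsf L
$$
*have norm at most $C|\hbar|\,\|\eta\|_{S+1}$.*

*Proof.* Let $\phi$ be homogeneous of degree $d$. Then $\sum_{n\ge1}\|a_n\phi\|^2=d\|\phi\|^2$ and $\|a_{-n}\phi\|^2=\|a_n\phi\|^2+n\|\phi\|^2$. Therefore
$$
\begin{aligned}
|\hbar|^{-2}\|\mathsf L(w^j\otimes\phi)\|^2&=\sum_{n\ge1}\|a_n\phi\|^2+\sum_{n=1}^j\|a_{-n}\phi\|^2+\mathfrak b^2j^2\|\phi\|^2\\
&\le\big(2d+(1+\mathfrak b^2)j^2\big)\|\phi\|^2.
\end{aligned}
$$
Thus the norm of $\mathsf L$ grows polynomially with the total degree, and $\mathsf L$ is tame.

For fixed $j$, different values of $d$ give orthogonal images. So $\mathsf L\iota_{w^j}(E+1)^{-1/2}$ has norm at most $C|\hbar|(1+j)e^{Sj}$ at level $\sigma$. Summing over $j$ by Cauchy–Schwarz gives the first bound. The second is the transpose of the first at level $-\sigma$. ∎

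For a Laurent series $h$, put $\mathsf J[h]=\sum_{n\ne0}h_{-n}\mathsf J_n$. If $U$ has no constant term, put
$$
\mathcal D(U)=\exp\Big(-\hbar^{-2}\sum_{k\ge1}\frac{U_k\mathsf J_{-k}}k\Big)\exp\Big(\hbar^{-2}\sum_{k\ge1}\frac{U_{-k}\mathsf J_k}k\Big).
$$

**Lemma 3.2.** *If $|U|_{R_0}<\infty$, then $\mathcal D(U)$ is tame, and*
$$
\mathcal D(U)\mathsf J_n=(\mathsf J_n+U_n)\mathcal D(U),\qquad\langle1,\mathcal D(U)\phi\rangle=\phi\big|_{\tilde p_k=U_{-k}/\hbar}. \tag{3.1}
$$
*If $U$ is a $C^1$ function of $s$ in this norm and $\partial_sU=-w\partial_wh$, then*
$$
\partial_s\mathcal D(U)=\hbar^{-2}\big(\mathsf J[h]+\text{a scalar}\big)\mathcal D(U), \tag{3.2}
$$
*where the scalar is continuous in $s$.*

*Proof.* The identities used in Lemma 3.1 give $\|\mathsf J[h]\phi\|_\sigma\le|\hbar|\,|h|_{R_0}\|(E+1)^{1/2}\phi\|_\sigma$. So $\mathsf J[h]$ has norm at most $C|\hbar|\,|h|_{R_0}(\sigma-\sigma')^{-1/2}$ from level $\sigma$ to level $\sigma'$. Cutting $[\sigma',\sigma]$ into $m$ equal parts bounds the norm of $\mathsf J[h]^m$ by
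$$
\big(C|\hbar|\,|h|_{R_0}\big)^m\big(m/(\sigma-\sigma')\big)^{m/2}.
$$
Both exponential series therefore converge in operator norm and depend holomorphically on $U$. The second exponential translates $\tilde p_k$ by $U_{-k}/\hbar$, and the formulas follow from $[\mathsf J_k,\mathsf J_{-k}]=k\hbar^2$. ∎

### 3.2. The classical limit

For the rest of this section, $f$ is $\tilde P$ or $\tilde Q$, and $U$ is a Laurent series with no constant term and $|U|_{R_0}\le\frac12$.

**Lemma 3.3.** *For $k\ge1$,*
$$
\iota^{\mathsf t}\,T(U)\big(wf(T(U))\big)^k\iota=[w^{-k}]\int_0^{U(w)}f(y)^k\,dy .
$$

*Proof.* Both sides are convergent power series in the $U_n$, and each coefficient involves finitely many Taylor coefficients of $f$. It suffices to prove the identity for an arbitrary polynomial $f$. The identity then involves neither $\alpha$ nor $\hbar$, so we take $\alpha=1$ and treat $\hbar$ as a variable.

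The operator $\mathsf J^f_{-k}$ has a unique normally ordered expansion in the $\mathsf J_n$, with coefficients polynomial in $\hbar$. Define its symbol by setting $\hbar=0$ in these coefficients and replacing $\mathsf J_n$ by $U_n$. Commutators are $O(\hbar^2)$, so by (2.3) the symbol is the left-hand side.

At $\alpha=1$ the $e_\lambda$ are Schur functions. Let $\mathsf E_{i,j}$ be the matrix units acting on the infinite wedge. Theorem 2.1 and the Murnaghan–Nakayama rule give
$$
\mathsf J^f_{-k}=\hbar\sum_{m\in\mathbb Z+\frac12}\pi\big(\hbar(m+\tfrac k2)\big)\mathsf E_{m+k,m},\qquad\pi(y)=\prod_{j=1}^kf\big(y+\hbar(j-\tfrac{k+1}2)\big).
$$
With $\varsigma(z)=2\sinh(z/2)$, the boson–fermion correspondence (see, for example, [BDKS22]) states that
$$
\hbar\sum_me^{\theta\hbar(m+k/2)}\mathsf E_{m+k,m}=\frac\hbar{\varsigma(\theta\hbar)}\,[w^{-k}]\,{:}\exp\Big(\sum_{n\ne0}\frac{\varsigma(n\theta\hbar)}{n\hbar}\mathsf J_nw^n\Big){:}\,.
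$$
The symbol of this operator is $\theta^{-1}[w^{-k}]e^{\theta U}=[w^{-k}]\int_0^Ue^{\theta y}dy$. Extracting coefficients of $\theta$ and using $\pi=f^k+O(\hbar)$ gives the right-hand side. ∎

### 3.3. The quadratic remainder

**Proposition 3.4.** *There is $C_1=C_1(\alpha,r,M,S)$ such that, for all $k\ge1$,*
$$
\mathcal D(U)\,\mathsf J^f_{\mp k}=\Big(\varkappa+\mathsf J\big[(w^{\pm1}f(U))^k\big]+\hbar^2\mathcal E\Big)\mathcal D(U),
$$
*where:*

- *$\varkappa$ is a scalar, continuous in $U$, with $|\varkappa|\le(1+|\hbar|)C_1^k$;*
- *$|(w^{\pm1}f(U))^k|_{R_0}\le C_1^k$;*
- *$(E+1)^{-1/2}\mathcal E\,(E+1)^{-1/2}$ has norm at most $C_1^k$ at every level $|\sigma|\le S$.*

*Proof.* The second bound follows from (2.4). We treat $\mathsf J^f_{-k}$; for $\mathsf J^f_k$ the order of the factors is reversed and $w$ is replaced by $T(w^{-1})$.

Write $T=T(U)$. The resolvent $(\zeta-\mathsf L)^{-1}$ preserves the degree, so it has norm at most $1$ at every level. By Neumann series, the operators
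$$
\mathcal R=(\zeta-T-\mathsf L)^{-1},\qquad\mathcal R_0=(\zeta-T)^{-1}
$$
exist and have norm at most $2$ at all levels $|\sigma|\le S+1$. They satisfy
$$
\mathcal R-\mathcal R_0=\mathcal R_0\mathsf L\mathcal R=\mathcal R\mathsf L\mathcal R_0=\mathcal R_0\mathsf L\mathcal R_0+\mathcal R_0\mathsf L\mathcal R\mathsf L\mathcal R_0. \tag{3.3}
$$

By (3.1), $\mathcal D(U)\mathsf L=(T+\mathsf L)\mathcal D(U)$, and hence $\mathcal D(U)(\zeta-\mathsf L)^{-1}=\mathcal R\,\mathcal D(U)$. Consequently,
$$
\mathcal D(U)\mathsf J^f_{-k}=\iota^{\mathsf t}X_m\cdots X_1\iota\;\mathcal D(U),\qquad m=k(r+1)+1.
$$
Here $X_m=T+\mathsf L$, and every other $X_j$ is either $w$ or a factor $A+B\mathcal R$ coming from (2.4).

Let $X_j^0$ be obtained from $X_j$ by setting $\mathsf L=0$. It acts only on the variable $w$. Put $\Delta_j=X_j-X_j^0$. Expand the product and group the terms by their leftmost and rightmost $\Delta$:
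$$
X_m\cdots X_1=X^0_m\cdots X^0_1+\sum_jX^0_{>j}\Delta_jX^0_{<j}+\sum_{i>j}X^0_{>i}\,\Delta_iX_{i-1}\cdots X_{j+1}\Delta_j\,X^0_{<j},
$$
where $X^0_{>j}=X_m^0\cdots X_{j+1}^0$ and $X^0_{<j}=X^0_{j-1}\cdots X_1^0$.

We have $\Delta_m=\mathsf L$, and each other $\Delta_j$ is zero or $B(\mathcal R-\mathcal R_0)$. In the single sum, use the last expression in (3.3). In the double sum, use $\mathcal R_0\mathsf L\mathcal R$ for $\Delta_i$ and $\mathcal R\mathsf L\mathcal R_0$ for $\Delta_j$. After composing with $\iota^{\mathsf t}$ and $\iota$, three kinds of terms remain.

*The term without $\mathsf L$* is a scalar bounded by $C^k$.

*The terms with one $\mathsf L$* have the form $\iota_{\eta'}^{\mathsf t}\mathsf L\iota_\eta$, where $\eta,\eta'$ have norm at most $C^k$ at level $S+1$. The part $-\hbar\mathfrak b\,w\partial_w$ of $\mathsf L$ contributes a scalar bounded by $|\hbar|C^k$. The total coefficient of $\mathsf J_n$ is the derivative of $\iota^{\mathsf t}X_m^0\cdots X_1^0\iota$ with respect to $U_n$. By Lemma 3.3 it equals $[w^{-n}](wf(U))^k$, as required.

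*The terms with two $\mathsf L$'s* number at most $m^2$. Each has the form
$$
\iota_{\eta'}^{\mathsf t}\,\mathsf L\,Z\,\mathsf L\,\iota_\eta,
$$
with $\eta,\eta'$ as before. The operator $Z$ is a product of copies of $\mathcal R$ and of factors $X_j$ with $j<m$, so its norm is at most $C^k$. Lemma 3.1 bounds the two ends, each with a factor $|\hbar|$. The sum of these terms is $\hbar^2\mathcal E$. ∎

## 4. Absence of zeros

### 4.1. The spectral curve

We join the origin to the point $(p,q)$ by a path of classical fields whose velocity is a combination of the linear terms in Proposition 3.4. The endpoint is the spectral curve of [BCCG24, BDKS25], which we construct for infinitely many times.

**Lemma 4.1.** *Let $R\ge1$ and $\delta>0$. There is $\varepsilon=\varepsilon(R,\delta,r,M)>0$ with the following property. For each $(p,q)\in\mathbb D_\varepsilon$ there are Laurent series $U,\check U$ without constant term, continuous and piecewise $C^1$ in $s\in[0,2]$ for the norm $|\cdot|_R$, and a power series $\sum_{k\geq1}c_kw^k$, piecewise continuous in $s$ for the same norm, such that:*

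*(a) $U=\check U=0$ at $s=0$, while $U_{-k}=p_k$ and $\check U_{-k}=q_k$ at $s=2$;*

*(b) $|U|_R$, $|\check U|_R$ and $\sum_k|c_k|R^k$ are at most $\delta$;*

*(c) $\partial_sU=-w\partial_wh$ and $\partial_s\check U=w\partial_w\check h$, where*
$$
\begin{aligned}
h&=\sum_kc_k\big(w\tilde P(U)\big)^k,&\check h&=\sum_kc_k\big(w^{-1}\tilde Q(\check U)\big)^k&&\text{for }s<1,\\
h&=\sum_kc_k\big(w^{-1}\tilde Q(U)\big)^k,&\check h&=\sum_kc_k\big(w\tilde P(\check U)\big)^k&&\text{for }s>1.
\end{aligned}
$$

*Proof.* Constants in this proof depend only on $r$ and $M$. The functions $\log\tilde P$ and $\log\tilde Q$ vanish at $0$ and are uniformly bounded on $|z|\le1/(2M)$. Put $G=\tilde P/\tilde Q$.

Call a function *small* if it is holomorphic and $O(\sqrt\varepsilon)$ on an annulus $C\sqrt\varepsilon\le|x|\le(C\sqrt\varepsilon)^{-1}$. The positive and negative parts of a small function are small, and its norm $|\cdot|_R$ is at most $\delta$ once $\varepsilon$ is small enough.

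If $\varphi$ is small, the change of coordinate $X=xe^{\varphi(x)}$ has an inverse $x=Xe^{\psi(X)}$ with $\psi$ small, because $\psi\mapsto-\varphi(Xe^\psi)$ is a contraction. Such a change preserves smallness, with a larger $C$, and depends holomorphically on parameters. If $\varphi$ is holomorphic on the inner disc, so is $\psi$.

*The endpoint.* For a Laurent series $y(z)$, define
$$
w=z\exp\big(-[\log G(y)]_{\ge0}\big),\qquad\check w=z^{-1}\exp\big(-[\log G(y)]_{<0}\big),
$$
where the brackets select powers of $z$. Then $w\check wG(y)=1$. Consider the equation
$$
y=\Big[\sum_kp_kw^{-k}\Big]_{\le0}+\Big[\sum_kq_k\check w^{-k}\Big]_{>0}.
$$
Use the norm $|\cdot|_{1/\sqrt\varepsilon}$. On a ball of fixed small radius, $w^{-1}$ and $\check w^{-1}$ have norm at most $2/\sqrt\varepsilon$. The right-hand side therefore has norm and Lipschitz constant $O(\sqrt\varepsilon)$, and there is a small solution $y$.

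The series $y-\sum p_kw^{-k}$ contains only positive powers of $z$, and $y-\sum q_k\check w^{-k}$ contains none. Integrate these against $w^jd\log w$ for $j\geq0$ and against $\check w^jd\log\check w$ for $j\geq1$, respectively. We find that, as a Laurent series in $w$, the function $y$ has negative part $\sum p_kw^{-k}$ and no constant term. As a Laurent series in $\check w$, it has negative part $\sum q_k\check w^{-k}$.

*The path.* Pass to the coordinate $x=w/\tilde Q(y)$. Since $y\,d\log\tilde Q(y)$ is exact, $y$ has no constant term in $x$ either. Write $y=y_+(x)+y_-(x)$ and set
$$
y_s=\begin{cases}s\,y_+,&0\le s\le1,\\ y_++(s-1)y_-,&1\le s\le2,\end{cases}
\qquad w_s=x\tilde Q(y_s),\qquad\check w_s=\frac1{x\tilde P(y_s)}.
$$
Define $U$ and $\check U$ by $U(w_s)=y_s=\check U(\check w_s)$. They are small, and they have no constant term by the same exactness argument. Since $w_2=w$ and $\check w_2=\check w$, property (a) holds.

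Let $H(x)$ be the small function without constant term that satisfies $\partial_sy_s\,d\log x=-dH$. Differentiating $U(w_s)=y_s$ at fixed $x$ gives
$$
(\partial_sU)\,d\log w_s=\partial_sy_s\,d\log w_s-(\partial_s\log w_s)\,dy_s=\partial_sy_s\,d\log x=-dH,
$$
because $w_s/x$ is a function of $y_s$ alone. In the same way, $(\partial_s\check U)\,d\log\check w_s=dH$. So we may take $h$ and $\check h$ to be $H$, written in the coordinates $w_s$ and $\check w_s$.

For $s<1$, both $y_s$ and $H$ are holomorphic on the inner disc. We can thus write $H=\sum_{k\ge1}c_kX^k$ in the coordinate
$$
X=x\tilde P(y_s)\tilde Q(y_s)=w_s\tilde P(y_s)=\tilde Q(y_s)/\check w_s .
$$
For $s>1$, we have $H=\sum_{k\ge1}c_kx^{-k}$, and $x^{-1}=\tilde Q(y_s)/w_s=\check w_s\tilde P(y_s)$. This proves (c). Property (b) follows from smallness. ∎

### 4.2. The energy estimate

*Proof of Theorem 1.5.* Assume $M\varepsilon^2\le\frac13$. By Cauchy–Schwarz and (2.1), on $\mathbb D_\varepsilon$ we have
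$$
\sum_\lambda\big|W_\lambda\,e_\lambda(p/\hbar)e_\lambda(q/\hbar)\big|\le\exp\Big(|\hbar|^{-2}\sum_k\frac{(M\varepsilon^2)^k}k\Big)\le\exp\frac1{2|\hbar|^2}. \tag{4.1}
$$

Put $\sigma_0=-\frac12\log(2M)$ and $S=|\sigma_0|+3$. There are at most $2^d$ partitions of $d$, so
$$
\|\Omega\|_{\sigma_0}^2\le\sum_{d\geq0}2^dM^{2d}e^{4\sigma_0d}=2.
$$
Apply Lemma 4.1 with $R=\max(R_0,C_1)$ and $\delta=\frac1{20}$. This fixes $\varepsilon$ in terms of $\alpha,r,M$.

Let $\Phi(s)=(\mathcal D(U)\otimes\mathcal D(\check U))\Omega$. It is piecewise $C^1$ at every level below $\sigma_0$, and $\langle1,\Phi(2)\rangle=\tau_W(p,q)$ by (3.1). By (3.2),
$$
\partial_s\Phi=\hbar^{-2}\big(\mathsf J[h]\otimes1-1\otimes\mathsf J[\check h]+\text{a scalar}\big)\Phi. \tag{4.2}
$$

Take the first constraint in (2.5) if $s<1$, and the second if $s>1$. Apply $\mathcal D(U)\otimes\mathcal D(\check U)$, multiply by $c_k$, and sum over $k$. By Proposition 3.4 and Lemma 4.1, the sum converges and its linear part is exactly $\mathsf J[h]\otimes1-1\otimes\mathsf J[\check h]$. We use it to eliminate this operator from (4.2).

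The scalar terms are removed by setting $\Psi=e^{-\chi(s)}\Phi$ for a suitable function $\chi$ with $\chi(0)=0$. We obtain $\partial_s\Psi=\mathcal G\Psi$, where
$$
|\langle\Psi',\mathcal G\Psi\rangle_\sigma|\le\tfrac1{10}\,\|(E+1)^{1/2}\Psi'\|_\sigma\,\|(E+1)^{1/2}\Psi\|_\sigma \tag{4.3}
$$
for every $\Psi'$ and $-S\le\sigma<\sigma_0$. Here $E$ is the total degree on $\mathcal F\otimes\mathcal F$, and we used $2\sum_k|c_k|C_1^k\le\frac1{10}$. This estimate no longer involves $\hbar$.

Put $\sigma(s)=\sigma_0-1-s$ and
$$
\mathsf a(s)=\|\Psi\|^2_{\sigma(s)},\qquad\mathsf e(s)=\|E^{1/2}\Psi\|^2_{\sigma(s)}.
$$
Then (4.3) gives
$$
\mathsf a'\le-2\mathsf e+\tfrac15(\mathsf a+\mathsf e)\le-\mathsf e+\tfrac15\mathsf a .
$$
Since $\mathsf a(0)\le2$, we get $\mathsf a\le2e^{2/5}<3$ and $\int_0^2\mathsf e\le2+\frac65$. Hence $\int_0^2(\mathsf a+\mathsf e)<10$.

Finally, $\langle1,\Psi(0)\rangle=W_\emptyset=1$. Taking $\Psi'=1$ in (4.3) yields
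$$
|\langle1,\Psi(2)\rangle-1|\le\tfrac1{10}\int_0^2(\mathsf a+\mathsf e)^{1/2}ds\le\tfrac{\sqrt{20}}{10}<\tfrac12 .
$$
Therefore $\tau_W(p,q)=e^{\chi(2)}\langle1,\Psi(2)\rangle\ne0$.

Now let $(p,q)\in\mathbb D_\rho$. By homogeneity, $\sum_dt^d[\tau_W]_d$ has no zero in $|t|<(\varepsilon/\rho)^2$. Its logarithm vanishes at $t=0$ and has real part at most $1/(2|\hbar|^2)$ by (4.1). Carathéodory's inequality for Taylor coefficients gives (1.4). ∎

## 5. Borel summation

Fix
$$
G=\prod_{j=1}^r\frac{1-\kappa_jz}{1-\nu_jz},\qquad|\kappa_j|,|\nu_j|\le M.
$$
Put $N=1/\hbar$ and $F^{[d]}=\hbar^2[\log\tau_G]_d$. This is a rational function of $N$. It is regular at $N=\infty$ by (1.2), and its poles lie in
$$
\Sigma_d=\bigcup_j\nu_j\cdot[-\gamma d,\gamma d].
$$
Throughout, $(p,q)\in\mathbb D_\rho$ with $\rho\le\varepsilon$, and $\vartheta=(\rho/\varepsilon)^2$.

### 5.1. Bounds in fixed degree

**Lemma 5.1.** *Suppose that $0<|N|\le Kd$, and that $G_\lambda$ is finite with $|G_\lambda|\le M_1^{|\lambda|}$ for every $\lambda$ contained in the $d\times d$ square. Then $|F^{[d]}|\le\vartheta^d$, where $\varepsilon$ depends only on $\alpha,r,M,M_1,K$.*

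*Proof.* Let $W_\lambda=G_\lambda$ if $\lambda$ is contained in the square, and $W_\lambda=0$ otherwise. A partition can leave the square only through a box of content $d\sqrt\alpha$ or $-d/\sqrt\alpha$. Multiply the numerator and denominator of $G$ by
$$
\Big(1-\frac{Nz}{d\sqrt\alpha}\Big)\Big(1+\frac{N\sqrt\alpha\,z}d\Big).
$$
Both sides of the relation in Definition 1.4 then vanish at those two boxes. So $W$ is $(r+2,\max(M,M_1,\gamma K))$-admissible. Since $\tau_W$ and $\tau_G$ agree up to degree $d$, the claim follows from (1.4). ∎

**Proposition 5.2.** *Let $G$ be any rational weight as above, and put $K=2\gamma M$. There is $\varepsilon>0$ such that $|F^{[d]}|\le\vartheta^d$ whenever $|\hbar|\le1/(Kd)$. In particular, all the $F_g$ converge for $\rho<\varepsilon$, and*
$$
|F_g|\le K^{2g}(2g)!\qquad\text{on }\mathbb D_{\varepsilon/e}.
$$

*Proof.* If $|N|=Kd$, then $|G(\hbar\tilde c(\square))|\le3^r$ throughout the square. Apply Lemma 5.1 and the maximum principle. Cauchy's estimate gives $|[F_g]_d|\le\vartheta^d(Kd)^{2g}$, and we conclude using $d^{2g}\le(2g)!\,e^d$. ∎

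To obtain summability, we need the same bound close to the poles.

**Proposition 5.3.** *Suppose that $G$ is bounded at infinity, so that we may take all $\nu_j\ne0$.*

*(i) There is $M_1$ such that $|G_\lambda|\le M_1^{|\lambda|}$ whenever $|N-\nu_j\tilde c(\square)|\ge1$ for all $j$ and all $\square\in\lambda$.*

*(ii) There is $\varepsilon>0$ such that $|F^{[d]}|\le\vartheta^d$ whenever $\operatorname{dist}(N,\Sigma_d)\ge1$.*

*The constants are locally uniform in the $\kappa_j$ and $\nu_j$.*

*Proof.* For (i), it suffices to treat one factor, for which
$$
\Big|\frac{N-\kappa\tilde c}{N-\nu\tilde c}\Big|\le1+\frac{2M|\tilde c|}{|N-\nu\tilde c|}.
$$
Cut $\lambda$ into runs: the boxes with $\tilde c\ge0$ in each row, and the boxes with $\tilde c<0$ in each column. On a run of length $m$ we have $|\tilde c|\le\gamma m$.

Along the run, the points $\nu\tilde c$ form an arithmetic progression with step of modulus at least $|\nu|/\gamma$. The $i$-th closest of them to $N$ is therefore at distance at least $\max\big(1,(i-1)|\nu|/(2\gamma)\big)$. So the run contributes at most
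$$
\prod_{i=1}^m\Big(1+\frac{Cm}i\Big)\le(1+C)^m\frac{m^m}{m!}\le\big(e(1+C)\big)^m .
$$
This proves (i).

If $\operatorname{dist}(N,\Sigma_d)=1$, then $1\le|N|\le(\gamma M+1)d$, and (i) allows us to apply Lemma 5.1. The maximum principle on $\{\operatorname{dist}(N,\Sigma_d)\ge1\}\cup\{\infty\}$ gives (ii). ∎

### 5.2. The Borel transform

*Proof of Theorem 1.1.* The poles of $G$ are real, so $\Sigma_d=[-\Lambda d,\Lambda d]$. Let $\Gamma_d$ be the positively oriented curve at distance $1$ from this segment. Expanding at $N=\infty$ shows that
$$
\widehat F^{[d]}(\xi):=\sum_g[F_g]_d\,\frac{\xi^{2g}}{(2g)!}=\frac1{2\pi i}\oint_{\Gamma_d}e^{N\xi}F^{[d]}(N)\,\frac{dN}N .
$$
On $\Gamma_d$ we have $|N|\ge1$, and the length of $\Gamma_d$ is $4\Lambda d+2\pi$. Proposition 5.3(ii) gives
$$
|\widehat F^{[d]}(\xi)|\le(\Lambda d+1)\big(\vartheta\,e^{\Lambda|\operatorname{Re}\xi|}\big)^d\,e^{|\xi|}. \tag{5.1}
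$$
Summing over $d$ proves (i).

Suppose that $N_0=1/\hbar$ satisfies $\pm\operatorname{Im}N_0>1$. Exchanging the integrals and taking the residue outside $\Gamma_d$, we find
$$
N_0\int_0^{\mp i\infty}e^{-N_0\xi}\widehat F^{[d]}(\xi)\,d\xi=\frac1{2\pi i}\oint_{\Gamma_d}\frac{N_0}{N_0-N}F^{[d]}(N)\,\frac{dN}N=F^{[d]}(N_0).
$$
By (5.1) we may sum over $d$ under the integral. So the right-hand side of (1.3) equals $\sum_dF^{[d]}(N_0)$.

By Proposition 5.3(i), the untruncated family $(G_\lambda)$ is admissible at $N_0$, with constants independent of $N_0$. Theorem 1.5 shows that $\tau_G$ converges, is non-zero, and satisfies $\hbar^2\log\tau_G=\sum_dF^{[d]}(N_0)$. ∎

**Remark 5.4.** Take $\alpha=1$ and $G=1/(1-z)$, so that $\Lambda=1$. Let $p_k=s\rho^k$ and $q_k=\rho\,\delta_{k,1}$. By the formula for the Weingarten function of a full cycle [Col03], the coefficient of $s$ in $F^{[d]}$ is
$$
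\frac{\rho^{2d}}{d^2}\binom{2d-2}{d-1}\prod_{j=1}^{d-1}\frac1{1-j^2\hbar^2}.
$$
Hence $\partial_s\widehat F|_{s=0}$ dominates $\sum_dd^{-1}\rho^{2d}\cosh((d-1)\xi)$ coefficientwise, and its radius of convergence is at most $2\log(1/\rho)$. So this genus expansion diverges, and the bound $2\log(\varepsilon/\rho)$ in Theorem 1.1 is sharp up to an additive constant.

## 6. Applications

### 6.1. Refined topological recursion

*Proof of Corollary 1.2.* By (2.2), the three single Hurwitz tau functions of [CDO24], evaluated at $\tilde p=p/\hbar$, are the following cases of (1.1).

| Weight in [CDO24] | $G$ | $q_k$ |
|---|---|---|
| $\dfrac{(u_1+z)(u_2+z)}{v-z}$ | $\dfrac{1+z/u_2}{1-z/v}$ | $u_1(tu_2/v)^k$ |
| $\dfrac{u_1+z}{v-z}$ | $\dfrac1{1-z/v}$ | $u_1(t/v)^k$ |
| $\dfrac1{v-z}$ | $\dfrac1{1-z/v}$ | $\delta_{k,1}\,t/v$ |

Here $p_k$ is the weight of an internal face of degree $k$, and it vanishes for large $k$. Put $\nabla(X)=\sum_kkX^{-k-1}dX\,\partial_{p_k}$. The two main theorems of [CDO24] state that, for parameters at which the refined spectral curve is defined,
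$$
\omega_{g,n}=\nabla(X_1)\cdots\nabla(X_n)F_g \tag{6.1}
$$
as expansions at $X_i=\infty$, up to explicit shifts for $(g,n)=(0,1)$ and $(\frac12,1)$.

Choose $B\ge2$ with $|p_k|\le B^k$. The right-hand side of (6.1) is $\prod_idX_i/X_i$ times the coefficient of $s_1\cdots s_n$ in $F_g(p',q)$, where
$$
p'_k=p_k+k\sum_is_iX_i^{-k}.
$$
If $|X_i|\ge1$ and $|s_i|\le1/n$, then $|p'_k|\le(2B)^k$. Also $|q_k|\le(C|t|)^k$.

The series (1.1) is invariant under $(p_k,q_k)\mapsto(c^kp_k,c^{-k}q_k)$. This moves $(p',q)$ into $\mathbb D_\rho$ with $\rho^2=2BC|t|$, and $\rho<\varepsilon$ when $t$ is small. The bound (5.1) is uniform on $\mathbb D_\rho$, so Cauchy's formula in the $s_i$ carries both parts of Theorem 1.1 over to (6.1). ∎

For $\mathfrak b=0$ and finitely many non-zero times, [BCCG24, BDKS25] identify the right-hand side of (6.1) with the correlators of ordinary topological recursion for all rational weights. This gives the statement made after Corollary 1.2.

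### 6.2. The HCIZ and Brézin–Gross–Witten integrals

*Proof of Theorem 1.3.* With the stated values of $\hbar$, $p$ and $q$, the defining series of ${}_0F_0^{(\alpha)}$ [For10, Chapter 13] reads $I_n=\tau_W(p,q)$, where
$$
W_\lambda=\prod_{\square\in\lambda}\frac1{1+\hbar\tilde c(\square)}\quad\text{if }\ell(\lambda)\le n,\qquad W_\lambda=0\quad\text{otherwise}.
$$
A column of length $l\le n$ contributes at most $n^l(n-l)!/n!\le e^l$. Hence $|W_\lambda|\le e^{|\lambda|}$.

The first box of row $n+1$ has $\hbar\tilde c=-1$. So $W$ is $(2,e)$-admissible, with $P=1+z$ and $Q=(1+z)^2$. Choose $\varepsilon$ so that both Theorem 1.5 and Proposition 5.2 apply, the latter with $K=2\gamma$. Put $\rho=\varepsilon/e$. Then $I_n\ne0$, and
$$
\hbar^2\log I_n=\sum_{d\ge1}f_d,\qquad|f_d|\le e^{-2d}.
$$

Let $x=Kd\hbar$, so that $|\hbar^{2g}[F_g]_d|\le e^{-2d}x^{2g}$. If $x\le\frac12$, then $d\le n$ and $f_d=F^{[d]}=\sum_g\hbar^{2g}[F_g]_d$, and we bound the tail of this series. If $x>\frac12$, we bound $f_d$ and the first $m$ terms separately. In both cases,
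$$
\Big|f_d-\sum_{2g<m}\hbar^{2g}[F_g]_d\Big|\le3e^{-2d}(2x)^m\le3e^{-d}\,m!\,(2K\hbar)^m .
$$
Summing over $d\geq1$ proves the theorem with $C=4\gamma\sqrt\alpha$. ∎

The proof works for every $(p,q)\in\mathbb D_\rho$. Taking $q_k=\rho\,\delta_{k,1}$ gives the same conclusions for the $\beta$-deformed Brézin–Gross–Witten integral, whose formal expansion was found in [BCD23].

### 6.3. The Jacobi $\beta$-ensemble

Theorem 1.1 also recovers a finite-dimensional integral exactly from its genus expansion. Let $\operatorname{Re}a,\operatorname{Re}a'>0$, and let $\langle\,\cdot\,\rangle$ be the normalized integral over $[0,1]^n$ against
$$
\prod_ix_i^{a/\alpha-1}(1-x_i)^{a'/\alpha-1}\prod_{i<j}|x_i-x_j|^{2/\alpha}.
$$
Put $A=a+a'+2n-2$, $\hbar=\sqrt\alpha/A$, $u_1=n/A$ and $u_2=(a+n-1)/A$.

**Corollary 6.1.** *Suppose that $|\operatorname{Im}(a+a')|>\sqrt\alpha$ and $|p_k|\le1$ for all $k$. For small $t$, uniformly for $(u_1,u_2)$ in a compact subset of $\mathbb C\times\mathbb C^*$, the quantity*
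$$
\hbar^2\log\Big\langle\exp\Big(\frac A\alpha\sum_{i=1}^n\sum_{k\ge1}\frac{p_k(tx_i)^k}k\Big)\Big\rangle
$$
*equals the Borel sum (1.3) for $G=(1+z/u_2)/(1+z)$ and $q_k=u_1(tu_2)^k$.*

*Proof.* With $c=\sqrt\alpha\,\tilde c(\square)$, Kadell's integral [Kad97] states that
$$
\langle J_\lambda(x_1,\dots,x_n)\rangle=\prod_{\square\in\lambda}\frac{(n+c)(a+n-1+c)}{A+c}.
$$
Expanding the exponential by (2.1) and using (2.2) identifies the average with $\tau_G(p,q)$. Since $|\operatorname{Im}(1/\hbar)|>1$, Theorem 1.1 applies after rescaling the times as in Section 6.1. The uniformity comes from Proposition 5.3. ∎
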